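\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Griff}{\mathrm{Griff}}

\begin{document}

\title{Relative Periods and Infinite Generation of the Griffiths Group for Calabi-Yau Fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the theorem of Clemens on infinite generation to ten one-parameter families of Calabi-Yau fivefolds. They include the mirrors of seven of the eleven five-dimensional Calabi-Yau complete intersections in projective space. In each family we find infinitely many algebraic cycles whose Abel-Jacobi invariants are critical values of the relative periods of one pencil of divisors. We compute their leading terms at the large radius limit, and deduce that the Abel-Jacobi image of a very general member has infinite rank. Using $p$-adic relative periods, we then prove that the Griffiths group has infinite rank for every member away from the singular points of the Picard-Fuchs equation, including those defined over $\Q$. In both cases the cycles are detected by the holomorphic $5$-form, so they do not come from threefolds.
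\end{abstract}

\section{Introduction}
Open string mirror symmetry predicts that numbers of holomorphic discs on a Calabi-Yau manifold can be read from algebraic cycles on its mirror. The basic compact example is a pair of conics on the mirror quintic, whose Abel-Jacobi invariant reproduces the disc numbers of the real quintic \cite{MW}. This leads one to ask how many independent cycles a mirror family carries.

Let $X_z$ be a family of Calabi-Yau varieties of dimension $2m+1$, with holomorphic top forms $\Omega_z$ and Picard-Fuchs operator $\mathcal D$. If an algebraic $m$-cycle on $X_z$ bounds a chain $\Gamma$, then the integral
\begin{equation}
T(z)=\int_\Gamma\Omega_z
\end{equation}
is well-defined up to periods, and depends only on the class of the cycle in the Griffiths group of homologically trivial cycles modulo algebraic equivalence. When the cycle moves with $z$, we get an inhomogeneous Picard-Fuchs equation
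\begin{equation}\label{inhom}
\mathcal D\,T(z)=\mbox{an algebraic function of } z .
\end{equation}
For threefolds, it was proposed in \cite{JS}\cite{AHMM} to recover $T$ as a critical value of the relative period of a moving divisor. Li, Lian and Yau \cite{LLY} gave this method a mathematical foundation.

For threefolds the supply of cycles is infinite. Clemens \cite{Clemens} proved that the Abel-Jacobi image of a very general quintic has infinite rank, and Voisin \cite{Voisin} proved the same for the very general deformation of any non-rigid Calabi-Yau threefold. There are extensions to varieties such as the cubic sevenfold \cite{AC}, whose middle Hodge structure is a Tate twist of one of weight three. Calabi-Yau varieties of higher dimension behave differently. By a theorem of Green and Voisin \cite{Green}, a very general Calabi-Yau hypersurface of odd dimension at least five in projective space has torsion Abel-Jacobi image. Infinite generation in higher Hodge level is known for Kuga-Sato varieties and their products with powers of a CM elliptic curve \cite{Lil}\cite{BDLP}, following Schoen's work in dimension three \cite{Schoen}. These are isolated varieties attached to modular curves. To our knowledge, no mirror family of dimension greater than three was known to carry infinitely many independent functions $T$.

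In this paper we show that ten hypergeometric families of fivefolds do. A typical one is the pencil of anticanonical hypersurfaces
\begin{equation}\label{44}
u_0u_1u_2u_3\,v_0v_1v_2v_3=z\,(u_0+u_1+u_2+u_3)^4(v_0+v_1+v_2+v_3)^4
\end{equation}
in $\PP^3\times\PP^3$, which is birational to the mirror of the intersection of two quartics in $\PP^7$. We prove that {\it the Griffiths group of a resolution of (\ref{44}) has infinite rank for every $z\neq0,2^{-16}$}, and likewise for the other nine families. Our method does not reach the mirror of the septic hypersurface, or any dimension above five.

The paper is organized as follows. In section 2, we fiber each fivefold by products of two K3 surfaces and derive the inhomogeneous equation for the relative periods of a fiber. In section 3, we show that isogenies between the two K3 surfaces give critical loci of these relative periods. The critical values $T_N$, $N\geq2$, have $z^{1/(N+1)}$ as their lowest fractional power. This proves their independence, and the theorem of Clemens for a very general member (Theorem \ref{complex}). In section 4, we evaluate a $p$-adic relative period at roots of unity in a Serre-Tate coordinate, and obtain the result for every member (Theorem \ref{every}).

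Several ideas are borrowed. Separating cycles by their ramification is the strategy of \cite{Clemens}. Graphs of isogenies in the fibers of a pencil are the cycles of \cite{Schoen}\cite{BDP}. Their $p$-adic Abel-Jacobi images were computed on Kuga-Sato varieties in \cite{BDP}, and studied along towers of $p$-power conductor in \cite{Bur}. In our situation the base of the pencil is an arbitrary fiber of a map from a product of modular curves. It carries no Hecke correspondences, and we use no $L$-functions.

\section{Calabi-Yau Fivefolds and Their Relative Periods}
All cycles and homology groups have rational coefficients.

\subsection*{Four Pencils of K3 Surfaces}
Let $f$ be one of the following Laurent polynomials. We attach to it four constants.
$$
\begin{array}{c|c|cccc}
\mbox{type} & t_1t_2t_3\,f & \alpha & \kappa & b & a\\ \hline
(6) & (1+t_1+t_2+t_3)^6 & 1/6 & 1728 & 120 & 744\\
(4) & (1+t_1+t_2+t_3)^4 & 1/4 & 256 & 24 & 104\\
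(3,2) & (1+t_1+t_2)^3(1+t_3)^2 & 1/3 & 108 & 12 & 42\\
(2,2,2) & (1+t_1)^2(1+t_2)^2(1+t_3)^2 & 1/2 & 64 & 8 & 24
\end{array}
$$
The surface $\{1-xf=0\}\subset(\C^*)^3$ is birational to a K3 surface $Y_x$, with holomorphic form
$$
\omega_x=Res\,{1\over 1-xf}\prod_{i=1}^3{dt_i\over t_i}.
$$
The $Y_x$ form a smooth projective family, defined over $\bar\Q$, on a Zariski open set $U\subset\C^*-\{1/\kappa\}$. We recall three facts about them.

\medskip
\noindent (K1) The very general $Y_x$ has Picard number $19$. Its transcendental lattice is the sum of a hyperbolic plane and $\langle2d\rangle$, with $d=1,2,3,4$ respectively \cite{Dol}\cite{ILP}\cite{DHKOP}. Let $V$ be the corresponding rational local system of rank three. The periods of $\omega_x$ span the solutions of
\begin{equation}\label{K3PF}
\theta_x^3-x\,h(\theta_x),\qquad h(s)=\kappa(s+\alpha)(s+\tfrac12)(s+1-\alpha),\qquad \theta_x=x\pa_x .
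\end{equation}
Thus $V$ extends to $\C^*-\{1/\kappa\}$, its monodromy at $1/\kappa$ is a reflection, and the identity component of its algebraic monodromy group is $SO_3$.

\medskip
\noindent (K2) Near $x=0$, the periods of $\omega_x$ on a suitable basis of $V$ are $(2\pi i)^2\varpi\cdot(1,\tau,\tau^2)$, where
\begin{equation}\label{mirrormap}
\varpi(x)=1+bx+O(x^2),\qquad 2\pi i\,\tau=\log x+g(x),\qquad g(x)=ax+O(x^2).
\end{equation}
The inverse function $x(\tau)$ is a modular function \cite{LY}\cite{Dol}.

\medskip
\noindent (K3) The very general $Y_x$ has a Shioda-Inose structure, whose abelian surface is a product of two isogenous elliptic curves \cite{Mor}\cite{Dol}. After shrinking $U$, we therefore have, on a finite \'etale cover of $U$, a non-isotrivial elliptic scheme $E$ and a relative correspondence from $E\times E$ to $Y$ which maps $Sym^2H^1(E)$ isomorphically onto $V$. Both can be defined over $\bar\Q$. After composing with a projector, we may assume that the correspondence kills the natural complement of $Sym^2H^1(E)$ in $H^*(E\times E)$.

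\subsection*{Products of Two Pencils}
Take two polynomials $f,f'$ from the table, possibly equal. A prime will mark the objects attached to $f'$. We consider the hypersurface
\begin{equation}\label{five}
1-z\,f(t)f'(t')=0,\qquad (t,t')\in(\C^*)^6,\qquad z\neq0,\ {1\over\kappa\kappa'} .
\end{equation}
This gives ten families. Recall that the mirror of a Calabi-Yau complete intersection of degrees $(d_1,\dots,d_r)$ has an affine model with $r$ groups of variables, of sizes $d_1,\dots,d_r$. Each group has sum $1$, and the product of all the variables is $z$ \cite{BvS}. We bring (\ref{five}) to this form by dividing the terms of each linear factor of $f$ and $f'$ by their sum. The result is
$$
\begin{array}{c|c||c|c}
f,\ f' & \mbox{mirror of} & f,\ f' & \mbox{mirror of}\\ \hline
(4),(4) & \PP^7[4,4] & (3,2),(2,2,2) & \PP^{10}[3,2,2,2,2]\\
(6),(3,2) & \PP^7[6,2] & (2,2,2),(2,2,2) & \PP^{11}[2,2,2,2,2,2]\\
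(4),(3,2) & \PP^8[4,3,2] & (6),(6) & \PP(1^6,3,3)[6,6]\\
(4),(2,2,2) & \PP^9[4,2,2,2] & (6),(4) & \PP(1^7,3)[6,4]\\
(3,2),(3,2) & \PP^9[3,3,2,2] & (6),(2,2,2) & \PP(1^9,3)[6,2,2,2]
\end{array}
$$
For type $(6)$, one variable $u_0$ enters the product with exponent three. In the case $(6),(3,2)$ we multiply the three variables of the cubic group by $u_0$.

Put $x=1/f$ and $y=1/f'$, so that $xy=z$. Let $C_z=\{x\in U\,|\,z/x\in U'\}$, and let $X^0_z\to C_z$ be the smooth projective family with fibers
$$
D_x=Y_x\times Y'_{z/x}.
$$
It is birational to (\ref{five}). We choose a smooth projective compactification $X_z$ of $X_z^0$. Up to sign, the residue form of (\ref{five}) is
\begin{equation}
\Omega_z={dx\over x}\wedge\omega_x\wedge\omega'_{z/x}.
\end{equation}
We regard $V$ and $V'$ as local systems on $C_z$, and $V\otimes V'$ as a subsystem of $H^4(D_x)\cong H_4(D_x)$.

\begin{lem}\label{mono}
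The form $\Omega_z$ is holomorphic on $X_z$. The identity component of the algebraic monodromy group of $V\oplus V'$ on $C_z$ is $SO_3\times SO_3$. In particular, $V\otimes V'$ has no coinvariants.
\end{lem}
\begin{proof}
The exponents of (\ref{K3PF}) show that $\|\omega_x\|^2=\int\omega_x\wedge\bar\omega_x$ is locally bounded on $\C^*$, is $O(\log^2|x|)$ at $0$, and is $O(|x|^{-2\alpha}\log^2|x|)$ at $\infty$. Hence $\int\|\omega_x\|^2\|\omega'_{z/x}\|^2\,|dx/x|^2$ is finite. So $\Omega_z$ is square integrable, and it extends to $X_z$.

If the identity component were smaller, then by Goursat's lemma it would be the graph of an automorphism of $SO_3$. Its invariants in $Hom(V',V)$ would form a rank one local system $\chi$, with $V\cong V'\otimes\chi$. But at $x=1/\kappa$ the monodromy of $V$ is a reflection, while that of $V'$ is trivial because $\kappa z\neq1/\kappa'$.
\end{proof}

\subsection*{The $\beta$-term}
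For a local flat section $\lambda$ of $V\otimes V'$, put
$$
F_\lambda(x,y)=\int_\lambda\omega_x\wedge\omega'_y .
$$
By Lemma \ref{mono}, $x\otimes\lambda$ is the boundary of a $1$-chain $\sum\gamma_i\otimes\lambda_i$ on $C_z$ with coefficients in $V\otimes V'$. This sweeps out a $5$-chain $\Gamma$ in $X_z^0$ whose boundary lies in $D_x$ and represents $\lambda$. Since $\Omega_z$ vanishes on the fibers, the relative period is
\begin{equation}\label{relper}
\Pi_\lambda(x,z)=\int_\Gamma\Omega_z=\sum_i\int_{\gamma_i}F_{\lambda_i}{dx\over x}.
\end{equation}
In the coordinates $(x,z)$, write $\theta=z\pa_z$ and $\delta=x\pa_x$. In the coordinates $(x,y)$ these become $\theta=\theta_y$ and $\delta=\theta_x-\theta_y$. Put
$$
\mathcal D=\theta^6-z\,h(\theta)h'(\theta).
$$
By (\ref{K3PF}), every $F_\lambda$ is killed by $\theta_x^3\theta_y^3-z\,h(\theta_x)h'(\theta_y)$. Subtracting this operator from $\mathcal D$, we get
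\begin{equation}\label{beta}
\mathcal DF_\lambda=-\delta(\beta F_\lambda),\qquad
\beta=\theta_y^3(\theta_x^2+\theta_x\theta_y+\theta_y^2)-z\,h'(\theta_y)\,{h(\theta_x)-h(\theta_y)\over\theta_x-\theta_y}.
\end{equation}
This is the analogue of the $\beta$-term formula of \cite{LLY}.

\begin{prop}[Variation of Relative Periods]\label{variation}
We have
$$
\delta\,\Pi_\lambda=F_\lambda,\qquad \mathcal D\,\Pi_\lambda=-\beta F_\lambda .
$$
The periods of $\Omega_z$ over $H_5(X_z)$ are killed by $\mathcal D$.
\end{prop}
\begin{proof}
The two equations follow from (\ref{relper}) and (\ref{beta}), since the paths $\gamma_i$ can be kept fixed when $z$ moves a little.

For the last statement, choose the $X_z$ in a smooth projective family over a Zariski open set. The fibers $D_x$ have no odd cohomology, so $H^5(X_z^0)=H^1(C_z,H^4(D_x))$. By (\ref{beta}), the class $\mathcal D[\Omega_z]$ lies in the kernel $K$ of $H^5(X_z)\to H^5(X_z^0)$. Now $K$ is a subvariation of Hodge structure with $K^{5,0}=0$. Therefore $[\Omega_z]$ and all its derivatives lie in a complementary subvariation, and $\mathcal D[\Omega_z]=0$.
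\end{proof}

\section{Isogenies And Abel-Jacobi Map}
Let $\Griff(X_z)$ be the Griffiths group of $2$-cycles, and let $\mathcal P_z\subset\C$ be the $\Q$-span of the periods of $\Omega_z$. The component of the Abel-Jacobi map along $\Omega_z$ is
\begin{equation}\label{AJ}
AJ:\Griff(X_z)\to\C/\mathcal P_z,\qquad \pa\Gamma\mapsto\int_\Gamma\Omega_z .
\end{equation}
Chain integration of $\Omega_z$ gives zero modulo $\mathcal P_z$ on every cycle that comes by a correspondence from a homologically trivial cycle on a curve or a threefold, since these have no cohomology of type $(5,0)$ up to Tate twist. In particular, (\ref{AJ}) is well-defined modulo algebraic equivalence. Its image does not depend on the smooth projective model, because the graph of a birational map transports cycles and preserves $\Omega_z$.

\subsection*{Critical Loci}
Suppose that at a point $(x,y)\in U\times U'$ we have
\begin{equation}\label{crit}
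F_\lambda=\theta_xF_\lambda=\theta_yF_\lambda=0 .
\end{equation}
The form $\omega_x\wedge\omega'_y$ and its two first derivatives span $F^3(V\otimes V')$, so $\lambda$ is a Hodge class on $D_x$. By (K3), it is the image of a Hodge class on $E^2\times E'^2$. Hodge classes on a product of elliptic curves are generated by divisors. Hence $\lambda$ is the class of an algebraic $2$-cycle $Z_\lambda\subset D_x$. This cycle is homologically trivial in $X_z$, and
\begin{equation}
AJ(Z_\lambda)=\Pi_\lambda(x,z).
\end{equation}
Note that (\ref{crit}) makes $x$ a degenerate critical point of $\Pi_\lambda(\cdot,z)$. For fixed $z$ we have three equations in one unknown. Nevertheless they have infinitely many solutions, because $F_\lambda$ can be a perfect square.

\subsection*{Large Radius Limit}
Fix $\epsilon>0$ so that the series $\varpi,g,\varpi',g'$ converge beyond radius $\epsilon$ and the punctured disk of that radius lies in $U\cap U'$. Let $N\geq2$. By (K2), there is a rational class $\lambda_N$ with
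\begin{equation}
F_{\lambda_N}=(2\pi i)^2\,\varpi(x)\varpi'(y)\,\ell^2,\qquad \ell=2\pi i(\tau'-N\tau).
\end{equation}
The equations (\ref{crit}) hold along the curve $\ell=0$. Put
$$
\xi=z^{1/(N+1)},\qquad x=\xi e^u,\qquad y=\xi^Ne^{-u}.
$$
Then
$$
\ell=-(N+1)u-Ng(x)+g'(y),
$$
so $\ell=0$ has a holomorphic solution $u=u_N(\xi)=O(\xi)$. Let $x_N(z)=\xi e^{u_N}$, and let $Z_N$ be the cycle in the fiber over $x_N(z)$. Its Abel-Jacobi invariant is
$$
T_N(z)=\Pi_{\lambda_N}(x_N(z),z).
$$
Since $x(\tau)$ and $y(\tau')$ are modular functions, the curve $\tau'=N\tau$ is algebraic. Along it $\lambda_N$ is an algebraic class, so all the partial derivatives of $F_{\lambda_N}$ restrict to algebraic functions. By Proposition \ref{variation} and the chain rule, $T_N$ satisfies an equation of the form (\ref{inhom}).

Next we compute $T_N$ modulo the ring $\mathcal O=\C\{z\}[\log z]$. Fix $x_*$ with $0<x_*<\epsilon$, and take $z$ small. By Proposition \ref{variation},
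$$
T_N(z)=\Pi_{\lambda_N}(x_*,z)+\int_{x_*}^{x_N(z)}F_{\lambda_N}{dx\over x},
\qquad \mathcal D\,\Pi_{\lambda_N}(x_*,z)\in\mathcal O .
$$
The operator $\mathcal D$ has a regular singularity at $z=0$ with all exponents zero. So it maps $\mathcal O$ onto itself, and all its solutions lie in $\mathcal O$. It follows that $\Pi_{\lambda_N}(x_*,z)$ and the closed periods lie in $\mathcal O$.

For the integral, expand
$$
\varpi(x)\varpi'(y)\,\ell^2=\sum_{k,l\geq0}x^ky^l\,P_{k,l}(u),
$$
where the $P_{k,l}$ are polynomials of degree at most two. At fixed $z$ we have $dx/x=du$, and a primitive is
$$
\Psi=\sum_{k,l\geq0}x^ky^l\,Q_{k,l}(u),\qquad {dQ_{k,l}\over du}+(k-l)Q_{k,l}=P_{k,l}.
$$
Here $Q_{k,l}$ is the polynomial solution, normalized by $Q_{k,k}(0)=0$. We only divide by nonzero integers, so $\Psi$ converges for $|x|,|y|<\epsilon$. At the lower endpoint, $y=z/x_*$ and $u=\log x_*-(\log z)/(N+1)$, so $\Psi\in\mathcal O$. At the upper endpoint $\Psi$ is holomorphic in $\xi$. From (\ref{mirrormap}),
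$$
P_{0,0}=(N+1)^2u^2,\qquad P_{1,0}=b(N+1)^2u^2+2aN(N+1)u .
$$
Hence $Q_{0,0}(u_N)=O(\xi^3)$ and $Q_{1,0}(0)=2b(N+1)^2-2aN(N+1)$. All other terms are $O(\xi^2)$, because $N\geq2$. We have proved

\begin{prop}[Leading Term Formula]\label{leading}
Modulo $\mathcal O$, the function $T_N$ is a power series in $z^{1/(N+1)}$ of the form
$$
T_N(z)\equiv(2\pi i)^2\,c_N\,z^{1/(N+1)}+O(z^{2/(N+1)}),\qquad c_N=2(N+1)\big(b(N+1)-aN\big).
$$
\end{prop}

In all four rows of the table we have $a\geq3b$. Therefore $c_N<0$.

\begin{thm}\label{complex}
In each of the ten families, the functions $T_2,T_3,\dots$ are linearly independent over $\C$ modulo periods. For every $z$ outside a countable set, the image of the Abel-Jacobi map (\ref{AJ}) has infinite dimension over $\Q$.
\end{thm}
\begin{proof}
In a linear relation, take the largest $N$ that occurs. The power $z^{1/(N+1)}$ appears in $T_N$. It does not appear in $T_M$ for $M<N$, or in any element of $\mathcal O$. So there is no relation.

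Fix $M$. The germs $T_2,\dots,T_M$ and the periods continue analytically to the universal cover of an algebraic curve which is finite over a Zariski open subset of the $z$-line. The equations (\ref{crit}) persist under continuation, so the values of the $T_N$ remain Abel-Jacobi invariants. There are countably many functions $\sum n_NT_N-\int_\gamma\Omega_z$ with $\gamma\in H_5(X_z)$ and with $n_N\in\Q$ not all zero. None of them vanishes identically, so each has countably many zeros. Hence the image of (\ref{AJ}) has dimension at least $M-1$ outside a countable set of values of $z$. Now let $M$ vary.
\end{proof}

\subsection*{Example: Mirror of $\PP^7[4,4]$}
For the family (\ref{44}) we have $b=24$, $a=104$ and
$$
\mathcal D=\theta^6-2^{16}z\,(\theta+\tfrac14)^2(\theta+\tfrac12)^2(\theta+\tfrac34)^2 .
$$
Proposition \ref{leading} gives $c_N=-16(N+1)(10N-3)$. Modulo $\mathcal O$, the first three invariants are
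$$
{T_2\over(2\pi i)^2}\equiv-816\,z^{1/3}+\cdots,\qquad
{T_3\over(2\pi i)^2}\equiv-1728\,z^{1/4}+\cdots,\qquad
{T_4\over(2\pi i)^2}\equiv-2960\,z^{1/5}+\cdots .
$$

\section{$p$-adic Relative Periods And Griffiths Group}
The countable set in Theorem \ref{complex} might contain every algebraic number. In this section we fix $z\in\bar\Q$, $z\neq0,1/\kappa\kappa'$, and drop it from the notation. We take $X$ to be defined over $\bar\Q$.

\subsection*{Cycles in an Ordinary Disk}
Let $S\to C$ be a connected finite \'etale cover on which the elliptic schemes $E,E'$ and the correspondences of (K3) are defined. Let $j,j'$ be the $j$-invariants. After shrinking $C$, we can choose nowhere vanishing algebraic differentials $\nu,\nu'$ on $E,E'$. The correspondences pull $\omega\wedge\omega'$ back to $R\,\nu_1\nu_2\nu'_1\nu'_2$ on $E^2\times E'^2$, where $R$ is a nonzero regular function on $S$. By Lemma \ref{mono},
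\begin{equation}\label{SL2}
\mbox{the algebraic monodromy group of } H^1(E)\oplus H^1(E') \mbox{ on } S \mbox{ is } SL_2\times SL_2 .
\end{equation}

Spread all these data over a ring of integers with finitely many primes inverted. Choose a large prime $p$ and an embedding $\bar\Q\subset\bar\Q_p$, so that the data have good reduction over $W=W(\bar{\mathbb F}_p)$ and $dj,dj'$ are nonzero modulo $p$.

Following \cite{CO}, consider the function $j-j'^{\,p^n}$ on the completed reduction of $S$. Its degree tends to infinity with $n$. Its differential is $dj$, so the multiplicities of its zeros are bounded. Hence the number of distinct zeros tends to infinity. We can therefore find $n\geq1$ and a zero $\bar s\in S(\bar{\mathbb F}_p)$ at which $E_{\bar s}$ is ordinary, $j\neq0,1728$, and $j$ is \'etale. The $n$-th power of Frobenius gives an isogeny
$$
\phi:E'_{\bar s}\to E_{\bar s}
$$
of degree $p^n$. It is an isomorphism on the physical $p$-adic Tate modules, and we choose generators of these which correspond under $\phi$.

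We use Serre-Tate theory in the form given in \cite{Katz}. Let $q,q'$ be the Serre-Tate parameters of $E,E'$ on the residue disk $\Delta$ of $\bar s$, and put
$$
w=q/q'^{\,p^n}.
$$
Since $j$ is \'etale at $\bar s$, the function $q-1$ is a coordinate on $\Delta$. So is $w-1$, because $d\log w\equiv d\log q$ modulo $p$. The isogeny $p^k\phi$ lifts to a point of $\Delta$ if and only if $w^{p^k}=1$ there. Thus each $\zeta\in\mu_{p^\infty}$, say of order $p^k$, gives a point $s_\zeta\in\Delta$ with $w=\zeta$ and an isogeny $\phi_\zeta$ lifting $p^k\phi$. The point $s_\zeta$ is algebraic, because it satisfies a modular equation in $j,j'$, and by (\ref{SL2}) no such equation holds identically.

On $\Delta$, the bundle $H^1_{dR}(E)$ has a basis $\nu_{can},\eta$ with
$$
\nabla\eta=0,\qquad\nabla\nu_{can}=\eta\,d\log q,\qquad\langle\nu_{can},\eta\rangle=\pm1 ,
$$
and similarly for $E'$. We have $\nu=\psi\,\nu_{can}$ and $\nu'=\psi'\nu'_{can}$, where $\psi,\psi'$ are units of $W[[w-1]]$. The crystalline action of $\phi$ is the horizontal map
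\begin{equation}\label{phi}
\phi^*\eta=\eta',\qquad \phi^*\nu_{can}=p^n\nu'_{can}+(\log w)\,\eta' ,
\end{equation}
and $\phi_\zeta$ acts on the fiber at $s_\zeta$ by $p^k\phi^*$.

Let $Z_\zeta$ be $p^{-2k}$ times the image of the graph of $\phi_\zeta\times\phi_\zeta$ under the correspondences of (K3). It is a $2$-cycle over $\bar\Q$ in a fiber of $X^0$. Its class lies in $V\otimes V'$, so it is homologically trivial in $X$. The de Rham classes of all the $Z_\zeta$ are the values of a single horizontal section $\lambda$ on $\Delta$, namely the image of $Sym^2\phi^*$. By (\ref{phi}),
\begin{equation}\label{G}
\langle\lambda,\omega\wedge\omega'\rangle{dx\over x}=\pm R\,\psi^2\psi'^2(\log w)^2{dx\over x}=G(w)(\log w)^2{dw\over w},
\end{equation}
where the last equality defines $G\in W[[w-1]][1/p]$.

\begin{lem}\label{nonconstant}
The function $G$ is not constant.
\end{lem}
\begin{proof}
The function $\psi=\pm\langle\nu,\eta\rangle$ is a nonzero solution of the Picard-Fuchs equation of $(E,\nu)$. Also $d\log q=\sigma/\psi^2$, where $\sigma=\pm\langle\nu,\nabla\nu\rangle$ is an algebraic $1$-form. The same holds for $E'$. If $G$ were a constant $c$, then (\ref{G}) would give
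$$
\pm R\,\psi^2\psi'^2{dx\over x}=c\left({\sigma\over\psi^2}-p^n{\sigma'\over\psi'^2}\right).
$$
The Gauss-Manin connection has regular singularities, so by (\ref{SL2}) its differential Galois group is $SL_2\times SL_2$. For every constant $t\neq0$, some element of this group sends $(\psi,\psi')$ to $(t\psi,t\psi')$. It multiplies the left side by $t^4$ and the right side by $t^{-2}$. This is impossible, since $R\neq0$.
\end{proof}

\subsection*{The $p$-adic Abel-Jacobi Map}
We need two results from $p$-adic Hodge theory. Let $L$ be a finite extension of $\Q_p$ over which our data are defined, and let $k$ be its residue field.

\medskip
\noindent (P1) The \'etale Abel-Jacobi class of a homologically trivial $2$-cycle on $X_L$ is a crystalline extension of $\Q_p$ by $H^5_{et}(X_{\bar\Q_p},\Q_p(3))$ \cite{Nek}. The Bloch-Kato logarithm \cite{BK} identifies such extensions with $H^5_{dR}(X_L)/F^3$. It sends an extension to the difference between the Frobenius invariant lift of $1$ and a lift of $1$ in the Hodge filtration. This construction is compatible with correspondences and with extension of $L$.

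\medskip
\noindent (P2) Let $D\subset X$ be a divisor which is smooth over the integers of $L$. Then $H^5_{et}(X-D)$ is crystalline. Its Frobenius module is $H^5_{rig}(X_k-D_k)$, filtered by means of $H^5_{dR}(X_L-D_L)$, and this is compatible with the Gysin sequence \cite{Fal}\cite{Yam}. When $D$ varies over a residue disk, the comparison with de Rham cohomology identifies rigid cohomology classes with horizontal sections of the Gauss-Manin connection \cite{BO}\cite{Fal}.

\medskip
Pairing the class in (P1) with $\Omega$, we get a homomorphism
$$
AJ_p:\Griff(X_{\bar\Q})\to\bar\Q_p .
$$
Indeed, a correspondence from a curve or a threefold maps its odd cohomology into $F^1H^5_{dR}(X)$, which is orthogonal to $\Omega$. So homologically trivial cycles coming from curves or threefolds are killed, and in particular algebraically trivial ones.

For a fiber $D$ of $X^0$, we have the Gysin sequence
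$$
0\to H^5(X)\to H^5(X-D)\to H^4(D)(-1)\to H^6(X).
$$
The extension attached to a homologically trivial $2$-cycle in $D$ is obtained by pulling this sequence back along the class of the cycle \cite[\S9]{Jan}. Since $\lambda$ is an algebraic class, a sufficiently divisible power $\varphi^r$ of Frobenius acts on $\lambda\in H^4(D)(-1)$ by $p^{3r}$. Its eigenvalues on $H^5(X)$ have absolute value $p^{5r/2}$. Hence $\lambda$ has a unique lift $e\in H^5_{rig}(X_k-D_k)$ with eigenvalue $p^{3r}$. By (P2), $e$ is a horizontal section over the whole of $\Delta$.

The group $H^5(X-D)$ is dual to $H^5(X,D)$, and $\Omega$ defines a class in $F^5H^5(X,D)$. We call
$$
\Phi(w)=\langle e,\Omega\rangle
$$
the {\it $p$-adic relative period}. It is a power series in $w-1$ over $W[1/p]$ which converges on $\Delta$. By the variation formula of \cite{LLY}, the covariant derivative of $\Omega\in H^5(X,D)$ is, up to sign, the image of $\omega\wedge\omega'\,dx/x$ under $H^4(D)\to H^5(X,D)$. So $d\Phi$ is given by (\ref{G}). On the other hand, a lift of $\lambda(s_\zeta)$ to $F^3H^5(X-D)$ is orthogonal to $\Omega$. Combining this with (P1), we obtain

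\begin{prop}\label{padic}
With signs independent of $\zeta\in\mu_{p^\infty}$,
$$
AJ_p(Z_\zeta)=\pm\Phi(\zeta),\qquad w{d\Phi\over dw}=\pm G(w)(\log w)^2 .
$$
\end{prop}

\subsection*{Values at Roots of Unity}
\begin{lem}\label{roots}
Let $G\in W[[w-1]][1/p]$ be nonconstant, and let $\Phi$ be a power series in $w-1$ over $W[1/p]$ with $w\,d\Phi/dw=G(w)(\log w)^2$. Then the values $\Phi(\zeta)$, $\zeta\in\mu_{p^\infty}$, generate an infinite extension of $W[1/p]$.
\end{lem}
\begin{proof}
Suppose not. Then the values are fixed by an open subgroup of the cyclotomic Galois group $\mathbb Z_p^*$. So for some $u=1+p^r$ we have $\Phi(\zeta^u)=\Phi(\zeta)$ for all $\zeta$. Put $\Phi_u(w)=\Phi(w^u)-\Phi(w)$. Then
\begin{equation}\label{Gu}
w{d\Phi_u\over dw}=G_u(w)(\log w)^2,\qquad G_u(w)=u^3G(w^u)-G(w),
\end{equation}
and $G_u$ is bounded on $\Delta$. The zeros of $\log w$ on $\Delta$ are simple, and they are the points of $\mu_{p^\infty}$. The function $\Phi_u$ vanishes at these points, and by (\ref{Gu}) it vanishes to order at least three. Therefore
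$$
\Phi_u=(\log w)^3H
$$
with $H$ analytic on $\Delta$.

We claim that $H$ is bounded. Let $|\cdot|_\rho$ be the Gauss norm on $|w-1|=\rho$, which is multiplicative. As $\rho\to1$, the norm $|\log w|_\rho=\max_k p^k\rho^{p^k}$ lies between two positive multiples of $(1-\rho)^{-1}$. Since $|1/m|_p\leq m$, the $m$-th coefficient of $G_u(\log w)^2/w$ has absolute value $O(m^2)$. So the $m$-th coefficient of $\Phi_u$ has absolute value $O(m^3)$. Hence $|\Phi_u|_\rho=O((1-\rho)^{-3})$, which proves the claim.

Now (\ref{Gu}) reads
$$
G_u-3H=(\log w)\,w{dH\over dw}.
$$
The left side lies in $W[[w-1]][1/p]$, and the right side has infinitely many zeros. By Weierstrass preparation both vanish. So $H$ is constant, and hence so is $G_u$. Near $w=1$, write $G=\sum g_m(\log w)^m$. Then $(u^{m+3}-1)g_m=0$ for $m\geq1$, so $G$ is constant. This is a contradiction.
\end{proof}

\begin{thm}[Infinite Generation]\label{every}
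Consider any of the ten families (\ref{five}) and any complex number $z\neq0,1/\kappa\kappa'$. Let $\tilde X$ be a smooth projective model of (\ref{five}) over the algebraic closure of $\Q(z)$. Then $\Griff(\tilde X_\C)$ has infinite dimension over $\Q$. This remains true modulo the classes that come by correspondences from homologically trivial cycles on threefolds.
\end{thm}
\begin{proof}
By specialization, a cycle over an algebraically closed subfield of $\C$ which becomes algebraically trivial over $\C$ is already algebraically trivial. The same argument applies to classes coming from threefolds. So we may work over the algebraic closure of $\Q(z)$.

If $z$ is transcendental, embed this field in $\C$ so that $z$ avoids the countable set of Theorem \ref{complex}, and apply that theorem.

If $z$ is algebraic, choose $p$ above so that $\tilde X$ also has good reduction. Transport the $Z_\zeta$ to $\tilde X$ by the graph of a birational map from $X$. This does not change their images under $AJ_p$, which by Proposition \ref{padic} are the numbers $\pm\Phi(\zeta)$. By Lemmas \ref{nonconstant} and \ref{roots}, these numbers do not lie in a finite extension of $W[1/p]$. So they span a $\Q$-vector space of infinite dimension.

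In both cases the invariant that we used vanishes on classes coming from threefolds.
\end{proof}

\subsection*{The Remaining Families}
The four five-dimensional complete intersections not covered are those of degrees $(7)$, $(5,3)$, $(5,2,2)$ and $(3,3,3)$. Their mirrors are not products of two pencils from our table, and we do not know whether they carry infinitely many independent functions $T$. Nor do we know this for any hypergeometric mirror family of dimension at least seven. For algebraic $z$, Theorem \ref{every} concerns the Griffiths group and its $p$-adic invariants. We have not shown that the complex numbers $T_N(z)$ remain independent there.

\end{document}
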